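\documentclass[11pt]{article}
\usepackage[margin=.91in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{algorithm,algpseudocode}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lem}[theorem]{Lemma}
\newtheorem{defn}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{example}{Example}[section]

\def\R{\mathbb{R}}
\def\Rn{\R^n}
\def\BB{\mathbb{B}}
\def\poly{\mathrm{poly}}
\def\vol{\mathrm{vol}}
\def\dist{\mathrm{dist}}

\title{\LARGE\bf Complexity Aspects of Convex Polynomial Inequalities:\\ Every Fixed Degree Reduces to Degree Two}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle
\vspace{-3em}

\begin{abstract}
\noindent We study the complexity of deciding exactly whether a system of convex polynomial inequalities has a solution. We show that for every fixed degree, this can be done by solving polynomially many convex quadratically constrained problems. No sum of squares certificate of convexity, constraint qualification, or nondegeneracy assumption is needed. The underlying algorithm reaches accuracy $\epsilon$ with a number of subproblems that depends polynomially on $\log\log(1/\epsilon)$. Its analysis rests on a geometric result: as one zooms in on a point, a convex polynomial in $n$ variables changes shape only $O(n^2)$ times, and between these changes its shape can be recovered by linear algebra. In the Turing model, we deduce that feasibility of convex polynomial inequalities together with linear matrix inequalities is polynomial-time equivalent to semidefinite feasibility. In particular, exact convex polynomial feasibility of any fixed degree reduces to deciding whether a cubic polynomial has a local minimum.
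\end{abstract}

\section{Introduction}\label{Sec: Intro}

This paper is about systems of the form
\begin{equation}\label{Eq: system}
f_1(x)\le 0,\ \ldots,\ f_m(x)\le 0,\qquad x\in B,
\end{equation}
where $B\subseteq\Rn$ is a closed convex set, such as $\Rn$ itself or a spectrahedron, and the $f_i$ are convex polynomials. We distinguish three classes of constraints:
\begin{enumerate}
\item[(i)] \emph{convex quadratic} polynomials,
\item[(ii)] \emph{sos-convex} polynomials, i.e., those whose Hessian is $M(x)^TM(x)$ for a polynomial matrix $M$,
\item[(iii)] arbitrary \emph{convex} polynomials.
\end{enumerate}
Each class strictly contains the previous one, already in degree four~\cite{AP}. Throughout, the degree is fixed while $n$ and $m$ grow. Convexity of the input is a promise, since testing it is NP-hard~\cite{AOPT}.

Our starting point is the work of Ahmadi and Zhang~\cite{AZ}. They showed that a local minimum of a cubic polynomial can be found with polynomially many calls to an oracle, E-SDP, that solves semidefinite programs exactly. They also showed that the problem is at least as hard as strict semidefinite feasibility. Their algorithm minimizes the cubic over the region where it is convex, and it succeeds because of a sum of squares identity that is special to degree three. This suggests two questions about convexity in higher degree.
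\begin{enumerate}
\item[{\bf Q1:}] Do polynomially many calls to E-SDP decide (\ref{Eq: system}) when no sum of squares identity is available?
\item[{\bf Q2:}] If so, does the reduction hold in the Turing model, with an oracle that only answers semidefinite feasibility questions with rational data?
\end{enumerate}

For classes (i) and (ii) the answers are known, as the constraints have explicit semidefinite representations~\cite{HN}. That approach does not cover class (iii), where there are even convex forms that are not sums of squares~\cite{Ble}. Sum of squares hierarchies converge finitely on convex problems under regularity assumptions~\cite{Las,dKL}, but these results do not bound the level by a constant. Slot, Steurer, and Wiedmer~\cite{SSW} recently showed that one convex polynomial can be \emph{approximately} minimized over a \emph{polyhedron} in polynomial time. For exact feasibility of (\ref{Eq: system}), the best upper bounds we know of are levels of the counting hierarchy, obtained by methods developed for general polynomial systems~\cite{Mei,OAI}.

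The difficulty is one of precision. The system
$$x_1\ge \tfrac12,\qquad x_{j+1}\ge x_j^4\quad(j=1,\ldots,n-1),\qquad x_n\le 0$$
is infeasible, yet it can be satisfied to within $2^{-4^{n-1}}$. A running time polynomial in $\log(1/\epsilon)$, such as that of the ellipsoid method, is therefore exponential at the accuracy that exact decisions require. Methods that solve a sequence of quadratically constrained subproblems can converge superlinearly~\cite{FLT}, but their guarantees are local and assume nondegeneracy. We give a method of this kind with a global guarantee and no such assumption.

By a \emph{quadratic subproblem over $B$} we mean the minimization of a linear function of $(x,v)\in B\times\R$ subject to polynomially many convex quadratic inequalities. Solving it means returning a minimizer or reporting that there is none. If $B$ is a ball, this is a convex quadratically constrained quadratic program (QCQP). If $B$ is a spectrahedron, it is a semidefinite program (SDP).

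\begin{theorem}\label{Thm: Approx}
Fix a bound on the degree. Let $R=2^{2^s}$ for a positive integer $s$, let $B$ be a compact convex subset of the ball of radius $R$, and let $f_1,\ldots,f_m$ be convex polynomials with real coefficients of magnitude at most $R$. If (\ref{Eq: system}) is feasible, then a point $x\in B$ with $f_i(x)\le 1/R$ for all $i$ can be found deterministically with $\poly(n,m,s)$ arithmetic operations, comparisons, and quadratic subproblems over $B$.
\end{theorem}

Following~\cite{AZ}, we write SDPF for the problem of deciding whether a linear matrix inequality (LMI) with rational data has a solution.

\begin{theorem}\label{Thm: Exact}
Fix a bound on the degree, and consider (\ref{Eq: system}) with rational data.
\begin{enumerate}
\item[(a)] If $B=\Rn$, feasibility can be decided exactly with polynomially many arithmetic operations, comparisons, and convex QCQPs.
\item[(b)] In the Turing model, the following problems are equivalent under polynomial-time Turing reductions: feasibility of (\ref{Eq: system}) with $B$ given by an LMI; SDPF; existence of a second-order point of a cubic polynomial; and existence of a local minimum of a cubic polynomial.
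\end{enumerate}
\end{theorem}

Thus Q1 and Q2 both have positive answers; see Table~\ref{Table: Summary}. We do not determine the complexity of SDPF itself, which is the main question left open by~\cite{AZ}. What we show is that a polynomial-time algorithm for it would solve convex polynomial feasibility in every fixed degree. This includes deciding whether a convex polynomial objective can be made at most a given rational number, since that is one more constraint.

\begin{table}[h]
\centering
\begin{tabular}{l|c|c}
{\bf Constraints} & {\bf Real number model} & {\bf Turing model}\\\hline
convex quadratic & one convex QCQP & reduces to SDPF\\\hline
sos-convex & one SDP \cite{HN} & reduces to SDPF \cite{HN}\\\hline
convex & polynomially many convex QCQPs & reduces to SDPF\\\hline
convex, with an LMI & polynomially many SDPs & equivalent to SDPF
\end{tabular}
\caption{Exact feasibility in fixed degree. The last two rows are proved in this paper.}
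\label{Table: Summary}
\end{table}

\subsection{Organization and Main Contributions of the Paper}

In Section~\ref{Sec: Geometry}, we show that the shape of a convex polynomial around a point changes at only $O(n^2)$ scales (Theorem~\ref{Thm: Breakpoints}). Away from these scales, the polynomial is close to a weighted homogeneous one (Theorem~\ref{Thm: Normal form}). In Section~\ref{Sec: Models}, we use this to compute a convex quadratic minorant that is very accurate at a point whose location is known only roughly (Theorem~\ref{Thm: Model}). Section~\ref{Sec: Algorithm} combines these minorants into Algorithm~\ref{Alg: Main} and proves Theorem~\ref{Thm: Approx}. Section~\ref{Sec: Exact} proves Theorem~\ref{Thm: Exact}, and Section~\ref{Sec: Conclusions} lists some open questions.

Several ingredients come from earlier work. The sets that we call sections, and estimates such as Lemma~\ref{Lem: Basic}, go back to Bruna, Nagel, and Wainger~\cite{BNW}. Bases adapted to such sets were used by McNeal~\cite{McN}. A weighted homogeneous normal form for a convex function, in the limit at a single point, is due to Schulz~\cite{Sch}. We need a version that covers all scales at once, with control of the dependence on $n$, and we prove it from scratch. The simulation of arithmetic by LMIs in Section~\ref{Sec: Exact} is in the spirit of Tarasov and Vyalyi~\cite{TV} and uses Ramana's duality theory~\cite{Ram}.

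\subsection{Preliminaries and Notation}

We fix an even integer $d\ge4$ that is larger than the degrees of the input polynomials. The notations $O(\cdot)$ and $\poly(\cdot)$ may depend on $d$, but never on the coefficients of the input. A quantity is \emph{moderate} if it is at most $2^{\poly(n)}$, and a vector, matrix, or polynomial is moderate if its norm is. The symbol $\gamma\in(0,1]$ denotes a constant depending only on $d$, and $\Delta_0$ denotes a polynomial in $n$. We decrease $\gamma$ and increase $\Delta_0$ finitely many times without renaming them. In particular, if $\Delta\ge\Delta_0$, a moderate multiple of $2^{-\gamma\Delta}$ can again be bounded by $2^{-\gamma\Delta}$.

Logarithms are in base two, and $\BB$ is the Euclidean unit ball. For a polynomial $g$, we let $\|g\|$ be the sum of the magnitudes of its coefficients. In degree at most $d$, this is within a factor $\poly(n)$ of $\max_{\BB}|g|$. An \emph{operation} is an arithmetic operation or a comparison of real numbers. Powers of two are computed by repeated squaring.

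For a differentiable function $f$, we write
$$D_f(x,z)=f(x)-f(z)-\nabla f(z)^T(x-z),\qquad J_f(x,z)=\frac{f(x)+f(z)}2-f\Big(\frac{x+z}2\Big).$$
The \emph{section} of $f$ at $z$ of \emph{height} $\beta>0$ is
$$S_f(z,\beta)=\{h\in\Rn \mid D_f(z+h,z)\le\beta\}.$$
In Sections~\ref{Sec: Geometry} and~\ref{Sec: Models}, $f$ is a strictly convex polynomial of degree at most $d$, and we drop the subscript $f$. Sections are then convex bodies, and $S(z,\beta)\subseteq S(z,\lambda\beta)\subseteq\lambda S(z,\beta)$ for $\lambda\ge1$.

\section{On the Geometry of Convex Polynomials Across Scales}\label{Sec: Geometry}

\subsection{Sections and Frames}

\begin{lem}\label{Lem: Basic}
There is an integer $C\ge1$, depending only on $d$, with the following properties.
\begin{enumerate}
\item[(a)] Write $D(z+\theta h,z)=\sum_{k=2}^d a_k\theta^k$. Any two of the numbers $D(z+h,z)$, $D(z,z+h)$, $J(z+h,z)$, and $\max_k|a_k|$ are within a factor $C$ of each other.
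\item[(b)] $D(z+\theta h,z)\le C\max\{\theta^2,\theta^d\}\,D(z+h,z)$ for all $\theta\in\R$. In particular, $-S(z,\beta)\subseteq CS(z,\beta)$.
\item[(c)] $D(x,y)\le C\,(D(x,z)+D(y,z))$.
\item[(d)] If $D(z,c)\le\beta$, then $S(c,\beta)\subseteq CS(z,\beta)$ and $S(z,\beta)\subseteq CS(c,\beta)$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $\phi(\theta)=D(z+\theta h,z)$. The first three numbers in (a) are the integrals over $[0,1]$ of $\phi''=|\phi''|$ against the weights $1-\theta$, $\theta$, and $\frac12\min\{\theta,1-\theta\}$. So all four numbers are norms of $\phi''$ in the space of univariate polynomials of degree at most $d-2$. This gives (a), and (b) follows by bounding the coefficients $a_k$.

The function $D(\cdot,z)$ is nonnegative and differs from $f$ by an affine function. Hence $J(x,y)\le\frac12(D(x,z)+D(y,z))$, and (c) follows from (a).

For (d), let $h\in S(c,\beta)$. By (c), $c-z+h\in O(1)S(z,\beta)$. By (a) and (b), $z-c\in O(1)S(z,\beta)$. Adding the two vectors gives the first inclusion. The second is symmetric, since $D(c,z)=O(\beta)$.
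\end{proof}

\begin{defn}
An invertible matrix $A$ is an \emph{$M$-frame} at $(z,\beta)$ if $M^{-1}A\BB\subseteq S(z,\beta)\subseteq MA\BB$. The \emph{rescaled polynomial} associated with $A$ is $g(h)=D(z+Ah,z)/\beta$.
\end{defn}

By Lemma~\ref{Lem: Basic}(b), the rescaled polynomial of an $M$-frame satisfies $\|g\|\le\poly(n)M^d$. We call a frame moderate if $M$ is. The next lemma allows us to test a proposed frame and to reset its quality.

\begin{lem}\label{Lem: Rounding}
There are a bound $M_0=\poly(n)$ and a procedure with the following behavior. Given $f,z,\beta$, a matrix $A$, and a positive integer $P$, it performs $\poly(n,P)$ operations and either rejects or returns an $M_0$-frame at $(z,\beta)$. It does not reject if $A$ is a $2^P$-frame.
\end{lem}

\begin{proof}
Let $g(h)=D(z+Ah,z)/\beta$, and let $\Gamma$ be the Gram matrix of the coefficient vectors of $\partial_1g,\ldots,\partial_ng$. For a threshold $W=\poly(n,2^P)$, we reject unless $\|g\|\le W$ and $\Gamma\succeq I/W$.

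Suppose $A$ is an $M$-frame with $M=2^P$. For any unit vector $w$ we have $g(0)=0$ and $g(2Mw)>1$. So $\partial_wg\ge1/(2M)$ somewhere in $2M\BB$, and $\|\partial_wg\|\ge1/\poly(M)$. The test is therefore passed for a suitable $W$.

Conversely, suppose the test is passed, and let $S'=\{g\le1\}$. Then $A$ is invertible and $W^{-1}\BB\subseteq S'$. For $w\in S'$ and $y\in\BB$, convexity gives
$$\nabla g(y)^Tw\le g(w)-g(y)+\nabla g(y)^Ty\le1+dW.$$
The same holds for $-w/C\in S'$. Thus $\|\partial_wg\|\le\poly(n,W)$, and the bound on $\Gamma$ yields $\|w\|\le\poly(n,W)$.

So $S'$ lies between two known balls. It has a weak separation oracle, obtained by evaluating $g$ and truncating its normalized gradient. The shallow-cut ellipsoid method~\cite[Theorem~4.6.1]{GLS} finds, in $\poly(n,P)$ operations, $a$ and $A'$ with $a+A'\BB\subseteq S'\subseteq a+\poly(n)A'\BB$. Since $0\in S'$ and $-a\in CS'$, the matrix $AA'$ is a $\poly(n)$-frame.
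\end{proof}

\subsection{The Shape of a Section Changes Few Times}

\begin{theorem}\label{Thm: Breakpoints}
For every $z\in\Rn$ and every compact interval $\mathcal I$, there is a set $T\subseteq\mathcal I$ of $O(n^2)$ \emph{breakpoints}, including the endpoints of $\mathcal I$, with the following property. For any two consecutive breakpoints, there are a basis $u_1,\ldots,u_n$ and integers $k_j\in\{2,\ldots,d\}$ such that, for all $t$ between them, the matrix $A_t$ with columns $2^{-t/k_j}u_j$ is a moderate frame at $(z,2^{-t})$.
\end{theorem}

\begin{proof}
Let $S_t=S(z,2^{-t})$, $U(t)=-\log\vol(S_t)$, and $\ell=n\log(n+1)$. The function $U$ is nondecreasing and $n$-Lipschitz.

We first show that $U$ is nearly convex. Fix $a<b$. By John's theorem and Lemma~\ref{Lem: Basic}(b), $S_a$ and $S_b$ have $\poly(n)$-frames. Two ellipsoids can be diagonalized simultaneously, so we may take these frames to have columns $u_j$ and $\lambda_ju_j$, with $\lambda_j>0$. Write $D(z+\sum_jy_ju_j,z)=\sum_\alpha c_\alpha y^\alpha$. Then
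$$|c_\alpha|\le\poly(n)2^{-a}\qquad\text{and}\qquad|c_\alpha|\lambda^\alpha\le\poly(n)2^{-b}.$$
For $t=(1-\theta)a+\theta b$ with $\theta\in[0,1]$, taking geometric means gives $|c_\alpha|\lambda^{\theta\alpha}\le\poly(n)2^{-t}$. So $S_t$ contains the image of $\BB/\poly(n)$ under the matrix with columns $\lambda_j^\theta u_j$. Therefore
$$U(t)\le(1-\theta)U(a)+\theta U(b)+O(\ell).$$
It follows that the convex envelope $\hat U$ of $U$ on $\mathcal I$ satisfies $\hat U\le U\le\hat U+O(\ell)$. The slopes of $\hat U$ lie in $[0,n]$. We can thus cut $\mathcal I$ into $O(n)$ intervals, on each of which these slopes lie in $[\sigma,\sigma+1/d!]$ for some multiple $\sigma$ of $1/d!$.

Let $[a,b]$ be one of these intervals, and take $u_1,\ldots,u_n$ as above. Let $c_{jk}$ be the coefficient of $y_j^k$, and put
$$\rho_j(t)=\max_{k:\,c_{jk}\ne0}\frac{t+\log|c_{jk}|}{k}.$$
By Lemma~\ref{Lem: Basic}, the largest $y$ with $\pm yu_j\in S_t$ is within a constant factor of $2^{-\rho_j(t)}$. So for a constant $C'$, the cross-polytope $X_t$ with vertices $\pm2^{-\rho_j(t)}u_j/C'$ lies in $S_t$. The function $V(t)=-\log\vol(X_t)$ is convex and piecewise linear, and its slopes are multiples of $1/d!$. By the choice of the basis, $V\le\hat U+O(\ell)$ at $a$ and at $b$.

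We claim that this bound holds on all of $[a,b]$. A one-sided slope of $V$ at $t$ is either at most $\sigma$ or at least $\sigma+1/d!$. In the first case,
$$V(t)\le V(a)+\sigma(t-a)\le\hat U(t)+O(\ell).$$
In the second case,
$$V(t)\le V(b)-(\sigma+1/d!)(b-t)\le\hat U(t)+O(\ell).$$
Hence $\vol(S_t)\le2^{O(\ell)}\vol(X_t)$. In coordinates where $X_t$ is the standard cross-polytope, a point of $S_t$ with a coordinate of magnitude $y$ forces $\vol(S_t)\ge\frac y2\vol(X_t)$. So $X_t\subseteq S_t\subseteq2^{O(\ell)}X_t$. To finish, we cut $[a,b]$ at the at most $nd$ points where some $\rho_j$ changes slope, and rescale the $u_j$ on each piece.
\end{proof}

\subsection{A Normal Form Between Breakpoints}

In our application, $z$ is an unknown solution of (\ref{Eq: system}), and we only know a nearby point $c$. We will repeatedly refer to the following situation, where $T$ is the set of breakpoints at $z$:
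\begin{equation}\label{Eq: far}
\beta=2^{-t},\quad t\in\mathcal I,\quad \dist(t,T)\ge\Delta\ge\Delta_0,\quad D(z,c)\le\beta,\quad A\text{ is an $M_0$-frame at }(c,\beta).
\end{equation}
We write $G(x)=D(c+Ax,c)/\beta$ and $\zeta=A^{-1}(z-c)$.

\begin{theorem}\label{Thm: Normal form}
Assume (\ref{Eq: far}). There are a decomposition $\Rn=V_2\oplus V_4\oplus\cdots\oplus V_d$ with moderate projections $\Pi_k$, and a polynomial
$$G_0(x)=(\text{affine function of }x)+H(x_{[2]},x_{[4]},\ldots,x_{[d]}),\qquad x_{[k]}=\Pi_k(x-\zeta),$$
such that $\|G-G_0\|\le2^{-\gamma\Delta}$ and the following hold.
\begin{enumerate}
\item[(i)] If $x_{[k]}$ is given weight $1/k$, then every term of $H$ has weight one.
\item[(ii)] For each $k$, no term of $H$ has degree exactly $k-1$ in $x_{[k]}$.
\item[(iii)] The restriction $H_k$ of $H$ to $V_k$ satisfies $H_k(w)\ge\|w\|^k/M$, with $M$ moderate.
\item[(iv)] For $0\le\tau\le\Delta$, the matrix $A\sum_k2^{-\tau/k}\Pi_k$ is a moderate frame at $(z,2^{-\tau}\beta)$.
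\end{enumerate}
\end{theorem}

\begin{proof}
In this proof $M$ denotes moderate quantities. Let $g(y)=\sum_\alpha c_\alpha y^\alpha$ be the rescaled polynomial of the frame $A_t$ from Theorem~\ref{Thm: Breakpoints}, and let $w(\alpha)=\sum_j\alpha_j/k_j$. The rescaled polynomials of $A_{t\pm\Delta}$ have coefficients $c_\alpha2^{\pm\Delta(1-w(\alpha))}$, and these are moderate. So the terms of $g$ with $w(\alpha)\ne1$ have total norm at most $\epsilon=M2^{-\Delta/d!}$. Let $g_0$ be the sum of the other terms, and let $y_{[k]}$ be the block of variables with $k_j=k$.

Since $A_t$ is a moderate frame, $g\ge1$ on a sphere of moderate radius. For $\Delta_0$ large enough, $g_0\ge1/2$ on that sphere. The restriction of $g_0$ to the block $y_{[k]}$ is a form of degree $k$, so it is at least $\|y_{[k]}\|^k/M$. In particular, the blocks with $k$ odd are empty.

Next, let $Z$ be the sum of the terms of $g_0$ of degree exactly $k-1$ in $y_{[k]}$. The remaining factor of such a term has weight $1/k$. It therefore involves only the variables $y'$ of the blocks beyond $k$, and it has degree at least two in them. Set the blocks before $k$ to zero, and take $\|y_{[k]}\|,\|y'\|\le1\le|\lambda|$. Convexity of $g$ gives
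$$0\preceq\nabla^2_{y'}\,g(\lambda y_{[k]},y')=\lambda^{k-1}\nabla^2_{y'}Z(y_{[k]},y')+O(M|\lambda|^{k-2}+M\epsilon|\lambda|^d).$$
As $k-1$ is odd, the two choices $\lambda=\pm\epsilon^{-1/(d+1)}$ show that $\|\nabla^2_{y'}Z(y_{[k]},y')\|\le M\epsilon^{1/(d+1)}$. Hence $\|Z\|\le M\epsilon^{1/(d+1)}$. We delete these terms from $g_0$, for every $k$.

Finally, let $L=A_t^{-1}A$. By Lemma~\ref{Lem: Basic}(d), $L$ and $L^{-1}$ are moderate, and $\|\zeta\|\le M_0$. The polynomial $G(x)$ differs from $g(L(x-\zeta))$ by an affine function. We obtain $G_0$ by replacing $g$ with $g_0$, and we let $V_k$ be the preimage under $L$ of the coordinate subspace of block $k$. The matrix in (iv) is then $A_{t+\tau}L$.
\end{proof}

\begin{example}
{\bf A breakpoint.} Let $f(x)=x^4$ and $z\ne0$. Sections at $z$ of height $\beta\gg z^4$ have width of order $\beta^{1/4}$, and those of height $\beta\ll z^4$ have width of order $\beta^{1/2}/|z|$. In the first range, the tangent line at the origin is a minorant of $f$ whose error at $z$ is far below $\beta$. The origin can be located from any point by solving the linear equation $f'''(x)=0$. In the second range, the quadratic Taylor polynomial at any point of the section has error far below $\beta$ on the section. Section~\ref{Sec: Models} combines these two mechanisms in $n$ variables.
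\end{example}

\begin{example}
{\bf The normal form need not be separable.} The polynomial $x_1^4+x_1^2x_2^4+x_2^8$ is convex and has weight one for the weights $(1/4,1/8)$. So property (ii) cannot be strengthened to exclude all mixed terms.
\end{example}

\section{Computing Quadratic Models}\label{Sec: Models}

\subsection{Recovering the Normal Form}

The procedures of this section receive a guess for $\Delta$. They run for any guess, and they are accurate when the guess satisfies (\ref{Eq: far}).

\begin{lem}\label{Lem: Recovery}
Given $G$ and a positive integer $\Delta$, one can compute matrices $\tilde\Pi_2,\tilde\Pi_4,\ldots,\tilde\Pi_d$ and a vector $\tilde u$ in $\poly(n,\log\Delta)$ operations such that, under (\ref{Eq: far}),
$$\|\tilde\Pi_k-\Pi_k\|\le2^{-\gamma\Delta}\quad\text{for all }k,\qquad\|\tilde u-(I-\Pi_2)\zeta\|\le2^{-\gamma\Delta}.$$
\end{lem}

\begin{proof}
We first give exact formulas in terms of $G_0$. Let $O_k$ be the orthogonal projector onto $F_k=V_2\oplus\cdots\oplus V_k$, so that $O_d=I$. A term of weight one with $k$ factors from $F_k$ must be a term of $H_k$. Hence, on $F_k$, the tensor $\nabla^kG_0(0)$ agrees with $\nabla^kH_k$ composed with $\Pi_k$. For $k\ge4$, consider the linear map
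$$w\mapsto\big((I-O_k)w,\ \nabla^kG_0(0)[O_kw,O_k\,\cdot\,,\ldots,O_k\,\cdot\,]\big).$$
It vanishes on $F_{k-2}$. Substituting $\Pi_kO_kw$ into the free arguments of its second component gives $k!\,H_k(\Pi_kO_kw)$. By (iii), its kernel is therefore exactly $F_{k-2}$, and its pseudo-inverse is moderate. This expresses $O_{k-2}$ through $O_k$, for $k=d,d-2,\ldots,4$.

We now go through $k=2,4,\ldots,d$. The matrix $P_k=(I-\sum_{j<k}\Pi_j)O_k$ is a moderate projection onto $V_k$. Consider
$$\Phi_k(x)=\nabla^{k-1}G_0(x)[P_k\,\cdot\,,\ldots,P_k\,\cdot\,].$$
By (i) and (ii), only $H_k$ contributes to $\Phi_k$, apart from a constant when $k=2$. So $\Phi_k$ is affine, its linear part $X_k$ satisfies $X_k=X_k\Pi_k$, and $\Phi_k(\zeta)=0$ for $k\ge4$. By (iii), $X_k$ is injective on $V_k$ with a moderate inverse. Thus the pseudo-inverse $(X_kP_k)^+$ is moderate, and
$$\Pi_k=P_k(X_kP_k)^+X_k\quad(k\ge2),\qquad\Pi_k\zeta=-P_k(X_kP_k)^+\Phi_k(0)\quad(k\ge4).$$

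These formulas start from the derivatives of $G_0$ at the origin. They use a constant number of sums, products, and pseudo-inversions of moderate arrays. We evaluate them with $G$ in place of $G_0$, replacing each pseudo-inverse by
$$\Psi_\nu(X)=(X^TX+\nu I)^{-1}X^T.$$
The singular value decomposition gives $\|\Psi_\nu(X)-X^+\|\le\nu\|X^+\|^3$. Moreover, $\Psi_\nu$ is $(1/\nu)$-Lipschitz in the operator norm, because it is a block of the real part of the resolvent of $\left[\begin{smallmatrix}0&X\\X^T&0\end{smallmatrix}\right]$ at $\mathrm i\sqrt\nu$. If the argument has error at most $2^{-\gamma'\Delta}$, the choice $\nu=2^{-\lceil\gamma'\Delta/2\rceil}$ thus gives a result whose error is a moderate multiple of $2^{-\gamma'\Delta/2}$. There are constantly many stages, so the claim follows.
\end{proof}

\subsection{Moving Between Scales}

We use the following count twice. Let $\mathcal I$ be an interval of length $\Lambda$, let $T\subseteq\mathcal I$ be finite and nonempty, and let $\Delta_1\ge1$ and $\gamma_1\in(0,1]$. Call a move from $t$ to $t'$ \emph{long} if $t'-t\ge1$ and, in case $\dist(t,T)\ge\Delta_1$, also $t'-t\ge\gamma_1\dist(t,T)$.

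\begin{lem}\label{Lem: Count}
A nondecreasing sequence in $\mathcal I$ has $O\big(|T|(\Delta_1+\gamma_1^{-1}\log(\Lambda+2))\big)$ long moves.
\end{lem}

\begin{proof}
The points at distance less than $\Delta_1$ from $T$ are covered by $|T|$ intervals of length $2\Delta_1$, and $O(\Delta_1)$ long moves start in each. For $j\ge0$, the points whose distance lies in $[2^j\Delta_1,2^{j+1}\Delta_1)$ are covered by $2|T|$ intervals of length $2^j\Delta_1$. In each of these, $O(1/\gamma_1)$ long moves start at such points.
\end{proof}

From now on, all heights are integer powers of two.

\begin{lem}\label{Lem: Zoom}
Given $f,z,\beta$, a moderate frame at $(z,\beta)$, and an integer $\Lambda\ge0$, one can compute an $M_0$-frame at $(z,2^{-\Lambda}\beta)$ in $\poly(n,\log(\Lambda+2))$ operations.
\end{lem}

\begin{proof}
We maintain an $M_0$-frame $A$ at $(z,2^{-t})$ while $t$ moves through $\mathcal I=[-\log\beta,\Lambda-\log\beta]$. For each power of two $\Delta$ with $1\le\Delta\le\max\mathcal I-t$, let $\tau$ be the largest multiple of $d!$ not exceeding $\gamma\Delta$. Apply Lemma~\ref{Lem: Recovery} with $c=z$, and submit $A\sum_k2^{-\tau/k}\tilde\Pi_k$ to Lemma~\ref{Lem: Rounding} at height $2^{-t-\tau}$, with a sufficiently large $P=\poly(n)$. Also submit $A$ itself with $\tau=1$, which is never rejected. Advance by the largest $\tau$ that is not rejected.

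If (\ref{Eq: far}) holds, the submitted matrix equals the frame of Theorem~\ref{Thm: Normal form}(iv) times $I+Z$, where $\|Z\|$ is at most a moderate multiple of $2^{\tau/2-\gamma\Delta}$. This is at most $1/2$ for $\Delta\ge\Delta_0$, so the matrix is not rejected. Hence every move is long, for some $\Delta_1=\poly(n)$ and some constant $\gamma_1$. Theorem~\ref{Thm: Breakpoints} and Lemma~\ref{Lem: Count} bound the number of moves.
\end{proof}

\subsection{Quadratic Minorants}

Given an $M_0$-frame $A$ at $(c,\beta)$, define the ellipsoid $E=c+M_1A\BB$, where $M_1=(1+C)M_0$. By Lemma~\ref{Lem: Basic} and the bound on the rescaled polynomial, there is an integer $N=\poly(n)$ such that
\begin{align}
&z+S(z,\beta)\subseteq E\subseteq z+S(z,N\beta)&&\text{whenever }D(z,c)\le\beta,\label{Eq: sandwich}\\
&D(x,c)\le N\beta,\quad D(x,y)\le N\beta\|A^{-1}(x-y)\|^2&&\text{for all }x,y\in E.\label{Eq: smooth}
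\end{align}

\begin{defn}
A \emph{model} of $f$ on $E$ is a triple $(q,p,e)$, where $q$ is a convex polynomial of degree at most two, $p:\Rn\to\Rn$ is affine, and $e\ge0$, such that
\begin{itemize}
\item $q\le f$ on the convex hull of $E\cup p(E)$,
\item $f(p(x))-q(p(x))\le e$ and $D_q(x,p(x))\le e$ for all $x\in E$.
\end{itemize}
\end{defn}

Informally, $p$ moves a point along directions in which $q$ is flat, to a place where $q$ is accurate. The simplest example is the \emph{tangent model}, in which $q$ is the linearization of $f$ at $c$, $p\equiv c$, and $e=0$.

\begin{theorem}\label{Thm: Model}
Given $f,c,\beta$, an $M_0$-frame $A$ at $(c,\beta)$, and any positive integer $\Delta$, one can compute a model $(q,p,e)$ of $f$ on $E$ in $\poly(n,\log\Delta)$ operations. Under (\ref{Eq: far}), this model satisfies
$$e\le2^{-\gamma\Delta}\beta\qquad\text{and}\qquad f(z)-q(z)\le2^{-\gamma\Delta}\beta.$$
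\end{theorem}

\begin{proof}
Since $f(c+Ax)$ is $\beta G(x)$ plus an affine function, it suffices to treat $G$ on $M_1\BB$. Using Lemma~\ref{Lem: Recovery}, let $p(x)=\tilde u+\tilde\Pi_2x$. Let $Q$ be the second-order Taylor polynomial of $G$ at $\tilde u$, which is convex. Convexity of $G$ also gives
$$\underline G(x):=G(p(x))+\nabla G(p(x))^T(x-p(x))\le G(x)\qquad\text{for all }x.$$
The ball of radius $r_0=M_1+\|\tilde u\|_1+M_1\sum_{i,j}|(\tilde\Pi_2)_{ij}|$ contains $M_1\BB$ and its image under $p$. Let $e_0$ be $r_0^d$ times the largest norm of the three polynomials
\begin{equation}\label{Eq: three}
\underline G(x)-Q(x),\qquad G(p(x))-Q(p(x)),\qquad D_Q(x,p(x)).
\end{equation}
Each of them is bounded by $e_0$ in magnitude on that ball. So $(Q-e_0,\,p,\,2e_0)$ is a model, whatever $\Delta$ is.

Now assume (\ref{Eq: far}). By (i) and (ii), $H$ is the sum of $H_2(x_{[2]})$ and a polynomial in $x_{[4]},\ldots,x_{[d]}$ whose terms have degree at least four. Carry out the construction with the exact data $G_0$, $\Pi_2$, and $(I-\Pi_2)\zeta$. The map $p$ then preserves $x_{[2]}$ and sets the other blocks to zero, and $Q$ is the affine function in $G_0$ plus $H_2(x_{[2]})$. So the three polynomials in (\ref{Eq: three}) vanish identically, and $G_0(\zeta)=Q(\zeta)$. The actual data differ from the exact data, which are moderate, by at most $2^{-\gamma\Delta}$. Hence $e_0$ and $|G(\zeta)-Q(\zeta)|$ are at most a moderate multiple of $2^{-\gamma\Delta}$.
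\end{proof}

A model can be used to locate a feasible point more precisely.

\begin{lem}\label{Lem: Localize}
Let $(q,p,e)$ be a model of $f$ on $E$, and let $K\subseteq E$ be a convex set on which $-Y\le q\le0$. If $x,z\in K$ and $f(z)\le0$, then $D(z,p(x))\le3C(Y+e)$.
\end{lem}

\begin{proof}
Write $y=p(x)$. As $q$ is quadratic, $D_q=4J_q$ is a squared seminorm of the difference of its arguments. We have $J_q(z,x)\le Y$, so $D_q(z,y)\le2(4Y+e)$. The function $f-q$ is at most $Y$ at $z$, at most $e$ at $y$, and nonnegative at their midpoint. Therefore
$$J_f(z,y)=J_{f-q}(z,y)+J_q(z,y)\le\frac{Y+e}2+\frac{4Y+e}2\le3(Y+e).$$
Lemma~\ref{Lem: Basic}(a) completes the proof.
\end{proof}

\section{Finding Solutions of Convex Polynomial Inequalities}\label{Sec: Algorithm}

In this section we prove Theorem~\ref{Thm: Approx}. We may assume that $R\ge(n+1)^d$, by increasing $s$ if necessary. We fix a solution $x^*$ of (\ref{Eq: system}), which is used only in the analysis.

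\subsection{Initialization and a Low-Accuracy Subroutine}

Let $\mu=R^{-d-1}/2$ and $\delta=1/(2R)$. We replace each $f_i$ by $f_i+\mu\|x\|^d-1/R$, and keep the name $f_i$. The new polynomials are strictly convex and satisfy $f_i(x^*)\le-\delta$. It suffices to find a point of $B$ where all of them are nonpositive. We write $D_i$ and $S_i$ for $D_{f_i}$ and $S_{f_i}$.

For each constraint, the algorithm keeps a center $c_i$, a height $\beta_i$, an $M_0$-frame $A_i$ of $f_i$ at $(c_i,\beta_i)$, and the associated ellipsoid $E_i$. It maintains the invariant
\begin{equation}\label{Eq: invariant}
D_i(x^*,c_i)\le\beta_i\qquad\text{and}\qquad\beta_i\ge\delta/2,\qquad i=1,\ldots,m.
\end{equation}

Initially $c_i=0$ and $\beta_i=\bar\beta=\mu\bar R^d$, where $\bar R=R/\mu$. The input polynomials have degree less than $d$. So $D_i(\bar Rh,0)/\bar\beta$ is $\|h\|^d$ plus a nonnegative polynomial whose terms have degree between $2$ and $d-1$ and coefficients of magnitude at most one. Hence $\bar RI$ is a $\poly(n)$-frame, which we pass to Lemma~\ref{Lem: Rounding}. The invariant holds since $\|x^*/\bar R\|\le\mu$. Heights will only decrease, so $t_i=-\log\beta_i$ stays in the interval $\mathcal I=[-\log\bar\beta,\log(2/\delta)]$, whose length is $\Lambda=O(2^s)$.

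We need the following standard subroutine, whose analysis is that of the Frank--Wolfe method.

\begin{lem}\label{Lem: Low accuracy}
Let $K\subseteq\bigcap_jE_j$ be a nonempty intersection of $B$ with polynomially many convex quadratic constraints. Let $\psi=\max_j(f_j/\beta_j+a_j)$ for given scalars $a_j$. Then a point $y\in K$ with $\psi(y)\le\min_K\psi+\eta$ can be found with $\poly(n,1/\eta)$ quadratic subproblems.
\end{lem}

\begin{proof}
Start at any $y_0\in K$, and let $y_{k+1}$ minimize over $x\in K$ the function
$$\max_j\Big(\frac{f_j(y_k)+\nabla f_j(y_k)^T(x-y_k)}{\beta_j}+a_j+N\|A_j^{-1}(x-y_k)\|^2\Big).$$
By (\ref{Eq: smooth}) and convexity, this function lies between $\psi(x)$ and $\psi(x)+N\max_j\|A_j^{-1}(x-y_k)\|^2$ on $K$. Evaluate it on the segment from $y_k$ to a minimizer of $\psi$. This shows that the gaps $\epsilon_k=\psi(y_k)-\min_K\psi$ satisfy $\epsilon_{k+1}\le(1-\lambda)\epsilon_k+4NM_1^2\lambda^2$ for all $\lambda\in[0,1]$. Taking $\lambda=2/(k+2)$, induction gives $\epsilon_k\le16NM_1^2/(k+2)$ for $k\ge1$.
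\end{proof}

\subsection{The Algorithm}

We use the following parameters, all of which lie between $1/\poly(n,m)$ and $\poly(n,m)$:
$$N_1=96C^2N,\quad\rho=\frac1{8Cm},\quad\omega=\frac\rho{4N},\quad\kappa=\frac\omega{mN_1},\quad\theta=\frac\kappa{4CN},\quad\eta=\frac{\theta\kappa}8.$$
In terms of the current heights, define
$$\psi_0=\max_j\frac{f_j}{\beta_j},\qquad\psi_i=\max\Big\{\psi_0,\ \frac{f_i}{\beta_i}+3m\rho\Big\},\quad i=1,\ldots,m.$$
To \emph{update constraint $i$ to $(c,\beta)$} means to set $(c_i,\beta_i)=(c,\beta)$ and to recompute $A_i$ and $E_i$ by Lemma~\ref{Lem: Zoom}. This is possible whenever $\beta$ is below the old height and the new pair satisfies (\ref{Eq: invariant}). Indeed, by Lemma~\ref{Lem: Basic}(d), the old frame is then a $C^2M_0$-frame at the new center and the old height.

\begin{algorithm}[H]
\caption{Algorithm for solving convex polynomial inequalities by quadratic subproblems.}\label{Alg: Main}
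\begin{algorithmic}[1]
\Loop\ (one \emph{phase})
\State For each $i$, list the tangent model on $E_i$ and the models of Theorem~\ref{Thm: Model} for $\Delta=1,2,4,\ldots\le\Lambda$
\State $K\gets B\cap\bigcap_iE_i\cap\{x\mid q(x)\le0\text{ for every listed model }(q,p,e)\}$
\Loop\ (one \emph{round})
\State Pick $x\in K$, and compute $Y_q=\max_K(-q)$ for every listed model
\State For each $i$, let $(q_i,p_i,e_i)$ be a listed model of $f_i$ with the smallest $Y_q+e$
\State $b_i\gets\min\{\beta_i,\ \text{least power of two that is at least }3C(Y_{q_i}+e_i)\}$\label{Line: b}
\State {\bf if} $b_i\ge\beta_i/(8CN)$ for all $i$ {\bf then} leave the inner loop
\State For each $i$ with $b_i<\beta_i$, update constraint $i$ to $(p_i(x),b_i)$ and set $K\gets K\cap E_i$\label{Line: jump}
\EndLoop
\State For $i=0,\ldots,m$, find $x^i\in K$ with $\psi_i(x^i)\le\min_K\psi_i+\eta$\label{Line: low}
\State {\bf if} $\psi_0(x^0)\le0$ {\bf then return} $x^0$
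\State For each $i\ge1$ with $\psi_i(x^i)>2\rho$ in line~\ref{Line: low}, update constraint $i$ to $(x^0,\beta_i/2)$\label{Line: halve}
\EndLoop
\end{algorithmic}
\end{algorithm}

The exponent of $b_i$ in line~\ref{Line: b} is found by binary search in $\mathcal I$. The inner loop makes large moves for constraints that are far from a breakpoint. Line~\ref{Line: halve} makes the small moves that carry a constraint across a breakpoint.

\subsection{Complexity and Correctness of Algorithm~\ref{Alg: Main}}

\begin{lem}\label{Lem: Invariant}
Throughout the algorithm, (\ref{Eq: invariant}) holds and $x^*\in K$.
\end{lem}

\begin{proof}
As long as (\ref{Eq: invariant}) holds, (\ref{Eq: sandwich}) gives $x^*\in E_i$. Every listed model of $f_i$ then has $q(x^*)\le f_i(x^*)\le-\delta$. Thus $x^*\in K$ and $Y_q\ge\delta$. By Lemma~\ref{Lem: Localize}, line~\ref{Line: jump} preserves (\ref{Eq: invariant}).

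Suppose that line~\ref{Line: halve} updates constraint $i$. Since $\eta\le\rho$, we have $\psi_i>\rho$ on $K$. So every point of $K$ with $\psi_0\le\rho$ satisfies $f_i>-3m\rho\beta_i$. Applied to $x^*$, this gives $\beta_i>\delta$. We also have $\psi_0(x^0)\le\psi_0(x^*)+\eta\le\rho$, so the same bound applies at the midpoint of $x^*$ and $x^0$. Hence $J_{f_i}(x^*,x^0)\le4m\rho\beta_i$, and $D_i(x^*,x^0)\le4Cm\rho\beta_i=\beta_i/2$.
\end{proof}

Shrinking one ellipsoid may allow others to shrink, which may in turn affect the first. The next lemma shows that this feedback dies out quickly.

\begin{lem}\label{Lem: Inner}
Each phase has $O(\log\Lambda)$ rounds. When the inner loop ends, every listed model $(q,p,e)$ of $f_i$ satisfies $Y_q+e\ge2\beta_i/N_1$.
\end{lem}

\begin{proof}
For a round, let $L=\max_i\log(\beta_i/b_i)\le\Lambda$. Suppose the round performs its updates, and use primes for the next round, so that $\beta_i'=b_i$. Let $\lambda=(CN2^L)^{-1/2}$.

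If $h\in K-x^*$, then $h\in S_i(x^*,N\beta_i)$ by (\ref{Eq: sandwich}). So $\lambda h\in S_i(x^*,\beta_i')$ by Lemma~\ref{Lem: Basic}(b). Using (\ref{Eq: sandwich}) again, we obtain
$$x^*+\lambda(K-x^*)\subseteq K'.$$
Each function $-q$ is concave and nonnegative at $x^*$, so $Y_q'\ge\lambda Y_q$. For every listed model of $f_i$, it follows that
$$3C(Y_q'+e)\ge3C\lambda(Y_q+e)\ge\lambda\beta_i'/2.$$
Thus $b_i'\ge\lambda\beta_i'/2$, which means that
$$L'\le1+\tfrac12\big(L+\log(CN)\big).$$
After $O(\log\Lambda)$ rounds we have $L\le3+\log(CN)$, and the loop ends. At that time $\beta_i\le8CNb_i\le48C^2N(Y_q+e)$ for every listed model of $f_i$.
\end{proof}

Let $T_i\subseteq\mathcal I$ be the set of breakpoints of $f_i$ at $x^*$. These sets do not change during the algorithm. We define long moves with $\gamma_1=\gamma/4$ and $\Delta_1=\max\{2\Delta_0,\ \gamma_1^{-1}\log(1/\eta)\}$.

\begin{theorem}\label{Thm: Progress}
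In every phase that does not return a point, the total change of some $t_i$ is a long move with respect to $T_i$.
\end{theorem}

\begin{proof}
Suppose a phase returns no point and makes no long move. Let $\Delta^{(i)}=\dist(t_i,T_i)$ at the start of the phase. Call constraint $i$ \emph{near} if $\Delta^{(i)}<\Delta_1$, and \emph{far} otherwise. Below, $K$ and $\beta_i$ have their values in line~\ref{Line: low}. We will construct $\tilde x\in K$ with $\psi_0(\tilde x)\le-2\eta$. This forces $\psi_0(x^0)<0$, which is a contradiction.

\smallskip\noindent{\bf Near constraints.}
A near constraint $i$ is never updated in this phase, since any update would make its move long. Its tangent model and (\ref{Eq: smooth}) therefore give
\begin{equation}\label{Eq: near upper}
f_i\le N\beta_i\quad\text{on }K.
\end{equation}
Moreover $\psi_i(x^i)\le2\rho$. That is, $f_j(x^i)\le2\rho\beta_j$ for all $j$, and $f_i(x^i)\le(2\rho-3m\rho)\beta_i$. Let $\bar x\in K$ be the average of $m$ points: $x^i$ for each near $i$, and $x^*$ for each far $i$. By convexity,
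\begin{equation}\label{Eq: near slack}
f_i(\bar x)\le-\rho\beta_i\quad\text{for every near }i.
\end{equation}

\smallskip\noindent{\bf Far constraints.}
For a far constraint $i$, one of the guesses $\Delta$ lies in $(\Delta^{(i)}/2,\Delta^{(i)}]$. This guess satisfies (\ref{Eq: far}) with $z=x^*$. Let $(\hat q_i,\hat p_i,\hat e_i)$ be its model, and let $r_i=f_i-\hat q_i$. By Theorem~\ref{Thm: Model}, $\hat e_i$ and $r_i(x^*)$ are at most $2^{-2\gamma_1\Delta^{(i)}}$ times the height at the start of the phase. The move of $t_i$ is not long, so the height has dropped by a factor of less than $2^{\gamma_1\Delta^{(i)}}$. Hence
\begin{equation}\label{Eq: far error}
\hat e_i\le\eta\beta_i\qquad\text{and}\qquad r_i(x^*)\le\eta\beta_i.
\end{equation}
Since $\eta\le1/N_1$, Lemma~\ref{Lem: Inner} provides a point of $K$ where $\hat q_i\le-\beta_i/N_1$. Let $\hat x\in K$ be the average of $m$ points: one such point for each far $i$, and $x^*$ for each near $i$. All the $\hat q_i$ are convex and nonpositive on $K$, so
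\begin{equation}\label{Eq: far slack}
\hat q_i(\hat x)\le-\beta_i/(mN_1)\quad\text{for every far }i.
\end{equation}

\smallskip\noindent{\bf Combining the two.}
Let $w=(1-\omega)\bar x+\omega\hat x$, $h=w-x^*$, and $\tilde x=x^*+\theta h\in K$.

For a near $i$, (\ref{Eq: near upper}) and (\ref{Eq: near slack}) give $f_i(w)\le-\rho\beta_i/2\le-\kappa\beta_i$. By convexity, $f_i(\tilde x)\le-\theta\kappa\beta_i\le-2\eta\beta_i$.

For a far $i$, (\ref{Eq: far slack}) gives $\hat q_i(w)\le-\kappa\beta_i$, so $\hat q_i(\tilde x)\le-\theta\kappa\beta_i=-8\eta\beta_i$. It remains to bound $r_i(\tilde x)$. By (\ref{Eq: sandwich}) and Lemma~\ref{Lem: Basic}(b),
$$D_i(x^*\pm\theta h,x^*)\le CN\theta^2\beta_i=2\eta\beta_i.$$
In particular, by (\ref{Eq: sandwich}), the point $x^*-\theta h$ lies in the ellipsoid on which the model was built. So $r_i(x^*-\theta h)\ge0$. As $\hat q_i$ is convex, the second difference of $r_i$ is at most that of $f_i$:
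$$r_i(x^*+\theta h)+r_i(x^*-\theta h)-2r_i(x^*)\le D_i(x^*+\theta h,x^*)+D_i(x^*-\theta h,x^*)\le4\eta\beta_i.$$
Together with (\ref{Eq: far error}), this gives $r_i(\tilde x)\le6\eta\beta_i$. Therefore $f_i(\tilde x)\le-2\eta\beta_i$, as required.
\end{proof}

\begin{proof}[Proof (of Theorem~\ref{Thm: Approx})]
Each $t_i$ is nondecreasing, and it stays in $\mathcal I$ by Lemma~\ref{Lem: Invariant}. By Theorems~\ref{Thm: Breakpoints} and~\ref{Thm: Progress} and Lemma~\ref{Lem: Count}, there are $O(mn^2(\Delta_1+s))$ phases. By Theorem~\ref{Thm: Model} and Lemmas~\ref{Lem: Zoom}, \ref{Lem: Low accuracy}, and~\ref{Lem: Inner}, each phase takes $\poly(n,m,s)$ operations and quadratic subproblems. The returned point lies in $B$ and satisfies the modified inequalities, so it satisfies the original ones to within $1/R$.
\end{proof}

\section{Exact Feasibility and the Turing Model}\label{Sec: Exact}

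\subsection{From High Accuracy to Exact Decisions}

We use two known bounds. Consider a set in $\R^k$ defined by $l$ equations and weak inequalities of bounded degree, with integer coefficients of magnitude at most $H$. There is an explicit bound $W=(2lH)^{2^{\poly(k)}}$ such that:
\begin{itemize}
\item if the set is nonempty, it has a point of norm at most $W$~\cite{BR};
\item if it is nonempty and compact, the minimum of a coordinate over it is either zero or at least $1/W$ in magnitude~\cite{JPT}.
\end{itemize}

\begin{lem}\label{Lem: Exact}
Let (\ref{Eq: system}) have rational data, with $B$ given by a possibly trivial LMI $\mathcal A(x)\succeq0$. Its feasibility can be decided with polynomially many operations and quadratic subproblems over the intersection of $B$ with a ball.
\end{lem}

\begin{proof}
Write the LMI as $\mathcal A(x)=ZZ^T$ with a square matrix variable $Z$. By the first bound, a feasible system has a solution of norm at most $R_1=2^{2^{s_1}}$, with $s_1$ polynomial in the input size. Apply the second bound to the coordinate $v$ on the compact set
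$$\{(x,Z,v)\mid\mathcal A(x)=ZZ^T,\ \|x\|^2\le R_1^2,\ 0\le v\le1,\ f_i(x)\le v\text{ for all }i\}.$$
This gives $R=2^{2^s}$, with $s$ polynomial, such that an infeasible system has no point of $B\cap R_1\BB$ with all $f_i\le1/R$. We may take $R$ larger than $R_1$ and than the magnitudes of all coefficients.

Run the algorithm of Theorem~\ref{Thm: Approx} over $B\cap R_1\BB$. Abort it if it exceeds its time bound or if a step cannot be carried out. The system is feasible if and only if the algorithm returns a point with all $f_i\le1/R$.
\end{proof}

\subsection{Removing Real Numbers from the Reduction}

The solutions of our subproblems are in general irrational, and they become the data of later subproblems. We now show that a Turing machine can handle them implicitly. Recall from~\cite{AZ} that E-SDP takes an SDP with real data and either returns its optimal value or reports that it is infeasible or unbounded.

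We use Ramana's theorem~\cite{Ram} in the following form. From an SDP (P), one can write down by polynomially many operations another SDP, its \emph{extended dual}, with the opposite sense of optimization. If (P) is feasible, then its value is finite if and only if the extended dual is feasible. In that case the extended dual has the same value and attains it.

\begin{lem}\label{Lem: Turing}
Suppose a decision problem with rational input is solved by a polynomial-time algorithm over the real numbers that uses only rational constants and may call E-SDP. Then it is solved by a polynomial-time Turing machine with an oracle for SDPF.
\end{lem}

\begin{proof}
The machine maintains a feasible system of LMIs with rational data. For each number $a$ computed so far, the system has two variables $\alpha,\alpha'$ that equal $a$ and $a^2$ in every solution. For inputs and constants, this is imposed by linear equations. A comparison is decided by temporarily adding a linear inequality and calling the oracle.

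Let $y$ be any variable, and let $y',y''$ be new variables. The constraint
$$\begin{bmatrix}1&\alpha&y\\ \alpha&\alpha'&y'\\ y&y'&y''\end{bmatrix}\succeq0$$
forces $y'=ay$. Indeed, the quadratic form of this matrix vanishes at $(-a,1,0)$, so that vector is in its null space. The constraint does not restrict $y$, as we can take $y''=y^2$. We may therefore add LMIs whose coefficients are previously computed numbers.

Arithmetic now takes two linear equations per operation, which define the result $u$ and its square $u'$. For $a\pm b$, they are $u=a\pm b$ and $u'=au\pm bu$. For $ab$, they are $u=ab$ and $u'=a(bu)$. For $a/b$, they are $bu=a$ and $bu'=au$.

Consider a call to E-SDP on a program (P). Let (P$'$) be its extended dual, and let (P$''$) be the extended dual of (P$'$). Testing (P) and (P$'$) for feasibility tells us whether the value $v$ of (P) is finite. If it is, then (P$'$) and (P$''$) both attain $v$, one as a minimum and the other as a maximum. We add the constraints of both programs and require both objectives to equal a new variable $u$. This subsystem is feasible and forces $u=v$.

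To obtain $v^2$, we first determine the sign of $v$. The case $v=0$ is trivial. Otherwise, we add a second copy of the subsystem, in which every constant term is multiplied by the variable $\pm u=|v|$. The solutions of the copy are $|v|$ times those of the original. So its objective variable equals $|v|v=\pm v^2$.

Each step adds a polynomial amount of data and does not duplicate the earlier system. The total size is therefore polynomial.
\end{proof}

\begin{proof}[Proof (of Theorem~\ref{Thm: Exact})]
Part (a) is Lemma~\ref{Lem: Exact} with $B=\Rn$.

For part (b), the subproblems in Lemma~\ref{Lem: Exact} are SDPs in which $x$ ranges over a compact set. A minimizer can be found with $n+1$ calls to E-SDP, by fixing the optimal value and then minimizing and fixing the coordinates in turn. By Lemma~\ref{Lem: Turing}, feasibility of (\ref{Eq: system}) reduces to SDPF. Conversely, SDPF is a special case of (\ref{Eq: system}).

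The remaining equivalences combine Lemma~\ref{Lem: Turing} with known results. Existence of a second-order point or of a local minimum of a cubic polynomial is decidable with polynomially many operations and calls to E-SDP~\cite[Section~6]{AZ}. So both problems reduce to SDPF. The proofs of~\cite[Theorems~5.3 and~5.4]{AZ} reduce SDPF to the first problem, and strict semidefinite feasibility to the second. Finally, SDPF and its strict version are polynomial-time equivalent by a result of Meiburg~\cite[Section~5.1]{Mei}.
\end{proof}

\section{Conclusions and Future Directions}\label{Sec: Conclusions}

We have shown that exact feasibility of convex polynomial inequalities of any fixed degree reduces to convex quadratic subproblems, and in the Turing model to SDPF. Although convexity and sos-convexity are different properties, they therefore lead to equivalent feasibility problems once LMIs are allowed. Besides the complexity of SDPF itself, we leave two questions open.

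\subsection{Growing Degree}

The exponents in our bounds depend on the degree, and we have not tried to make them small. The constant $\gamma$ is affected both by the spacing $1/d!$ of the weights and by the repeated square roots in Lemma~\ref{Lem: Recovery}. We do not know whether the reduction can be made polynomial for sparse polynomials whose degree is given in unary.

\subsection{Convexity on a Subset}

Our proofs use convexity on both sides of a solution, for instance at the reflected point $x^*-\theta h$ in Theorem~\ref{Thm: Progress}. The cubic polynomials of~\cite{AZ} are convex only on a spectrahedron, and their minimizers may lie on its boundary. A common generalization of the two results would reduce to SDP the minimization of a polynomial of fixed degree over any spectrahedron on which it is convex. The same question can be asked for hyperbolic programming.

\end{document}
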